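\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\tPhi}{\widetilde{\Phi}}
\newcommand{\VN}{V\~u Ng\d{o}c}

\begin{document}

\title{Semitoric systems in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

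\begin{abstract}
Semitoric integrable systems have so far been classified only in dimension four. We classify them in every dimension $2n$, with no assumption of simplicity or genericity. The invariant is a convex polytope, marked with sheets of codimension two and labeled by Taylor series, together with a new discrete datum, the winding class. For $n=2$ we recover the classifications of Pelayo--\VN\ and Palmer--Pelayo--Tang. The winding class cannot be omitted: there are infinitely many compact six-dimensional systems which differ in nothing else.
\end{abstract}

\maketitle

\section{Introduction}

An integrable system with $n$ degrees of freedom is toric if its $n$ integrals generate a torus action. Compact toric systems are classified by their moment polytopes in every dimension~\cite{De}. A semitoric system is only required to have $n-1$ periodic integrals, and its singularities must be non-degenerate and free of hyperbolic blocks. Focus-focus singularities may then occur, and a polytope no longer determines the system.

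\subsection{Semitoric systems: background and classification}

In dimension four, Pelayo and \VN~\cite{PVN09,PVN11} classified the simple semitoric systems. Palmer, Pelayo and Tang~\cite{PPT} removed the simplicity assumption, using the semi-local invariants of multiply pinched fibers from~\cite{PT}. Their invariant is a convex polygon with marked points labeled by Taylor series. Later Tang~\cite{Ta1} classified compact almost-toric systems, again in dimension four.

The classification of semitoric systems in higher dimensions is the first goal of the program proposed in~\cite{PVN12}. Several parts of their structure are understood. Wacheux~\cite{Wa13,Wa15} studied the image of the momentum map and found the asymptotics of the actions near a fiber with one focus-focus orbit. Ratiu, Wacheux and Zung~\cite{RWZ} studied convexity, and Sepe and Tolman~\cite{ST} proved that the fibers are connected in a more general setting. Semi-local invariants in dimension six appear in~\cite{CB}. To our knowledge no global classification was available for any $n\geq3$, even for systems with at most one focus-focus orbit in each fiber.

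\subsection{Main result and example}

Our main result is Theorem~\ref{thm:main}: \emph{for every $n\geq 2$, isomorphism classes of semitoric systems of dimension $2n$, compact or not, are in bijection with labeled semitoric polytopes in $\R^n$.} The case $n=2$ is the main theorem of~\cite{PPT}.

The marked points of~\cite{PPT} become sheets of codimension two. Sheets may cross, touch to infinite order, or coincide over a Cantor set, so the number of pinches of a fiber can jump along a sheet. This has two consequences.

The first is analytic. We attach Taylor series to each focus-focus value separately, as in dimension four, and we must prove that these pointwise data determine the smooth structure of the base where sheets collide. This is Proposition~\ref{prop:rigid}.

The second is topological. Between two collisions, one family of focus-focus orbits can wind around another. This gives a new invariant, the \emph{winding class}. In dimension four it only records the cyclic order of the pinches on each fiber. In Section~\ref{sec:example} we give infinitely many pairwise non-isomorphic compact systems of dimension six which have the same polytope, sheets, Taylor series and cyclic orders.

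\subsection{Sources of the method}

The idea of cutting the base comes from~\cite{Sy,VN07}. The regularized action and the use of Moser's method for flat functions come from~\cite{VN03}. The transition series and the cyclic gluing of local models come from~\cite{PT}. We absorb the twisting index into the action series, as in~\cite{PPT}. Our passage from local to global isomorphisms uses sheaf cohomology, in the manner of~\cite{Du,Zu,KL}. The winding class is a relative of the Chern classes of~\cite{Du,Zu} and of the paintings of~\cite{KT}. Our proofs do not use the four-dimensional classification.

\subsection{Structure of the paper}

In Section~\ref{sec:prelim} we extract the invariants from a system, and in Section~\ref{sec:invariant} we assemble them into one object. Section~\ref{sec:rigid} contains the analytic result, and Section~\ref{sec:class} proves the classification. Section~\ref{sec:special} makes it explicit in special cases. Section~\ref{sec:example} gives the example, and Section~\ref{sec:final} has final remarks.

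\section{Preliminaries}\label{sec:prelim}

Let $n\geq2$, $d=n-1$ and $T=\R^d/2\pi\Z^d$. We write points of $\R^n$ as $(x,y)\in\R^d\times\R$ and put $\pi(x,y)=x$. Let $\Aff$ be the group of functions $\langle a,x\rangle+a_0$ with $a\in\Z^d$ and $a_0\in\R$, and let $\ell^+=\max(\ell,0)$. A smooth function is \emph{flat} along a set if its Taylor series vanishes at each point of that set.

\begin{definition}
A \emph{semitoric system} is an integrable system $F=(J,H)\colon M\to\R^d\times\R$ on a connected symplectic $2n$-manifold such that
\begin{itemize}
\item $J$ is proper and is the moment map of an effective $T$-action;
\item all singular points of $F$ are non-degenerate and have no hyperbolic blocks.
\end{itemize}
Two such systems are \emph{isomorphic} if there is a symplectomorphism $\psi\colon M\to M'$ with $F'\circ\psi=(J,g(J,H))$, where $g$ is smooth and $\partial_yg>0$ on $F(M)$.
\end{definition}

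\subsection{Local models and focus-focus sheets}

We rely on two published results. The first is the convexity theorem for proper moment maps~\cite{LMTW,BK}: the set $P=J(M)$ is closed, convex and locally polyhedral, the fibers of $J$ are connected, and $J\colon M\to P$ is open.

To state the second, let $Q_{r,k}=T^*\T^r\times\C^k$. Its standard $\T^{r+k}$-action has moment map $(\eta,e)$, where $\eta$ is the cotangent coordinate and $e_j=|\xi_j|^2/2$ for $\xi\in\C^k$. On $\C^2$ define real functions $u,v$ by $zw=-v+\ii u$. Give $\C^2$ the symplectic form $\pm\operatorname{Re}(dz\wedge dw)$, with the sign for which the flow of $\operatorname{Re}f(zw)$, for $f$ holomorphic, is
\begin{equation}\label{eq:flow}
(z,w)\longmapsto\big(e^{-tf'(zw)}z,\ e^{tf'(zw)}w\big).
\end{equation}
Thus $u$ generates a circle action, while $v$ expands $z$ and contracts $w$.

\begin{theorem}[{Eliasson \cite{El}, Miranda--Zung \cite[Theorem 2.1]{MZ}; see also \cite{VNW,Wa15}}]\label{thm:nf}
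Let $O$ be a compact orbit of the joint flow of $F$ which is non-degenerate and has no hyperbolic blocks. Then a neighborhood of $O$ is symplectomorphic to a neighborhood of $\T^r\times\{0\}$ in some $Q_{r,k}\times(\C^2)^l$, in such a way that $F$ is the composition of $(\eta,e,u_1,v_1,\dots,u_l,v_l)$ with a local diffeomorphism of $\R^n$.
\end{theorem}

In~\cite{MZ} the model may be divided by a finite group acting freely. In the absence of hyperbolic blocks this group lies in the torus generated by $(\eta,e,u)$. Splitting the quotient torus as the product of the stabilizer of $O$ and a complement then gives an untwisted model.

\begin{lemma}\label{lem:types}
Every $T$-orbit $O$ is of one of the following three types.
\begin{enumerate}[label=\textup{(\alph*)}]
\item \emph{Ordinary.} Near $O$ the manifold is $Y\times\R^2$. Here $Y$ is a toric manifold for $T$ with moment map $J$, and $\R^2$ has Darboux coordinates $(H,\tau)$ with $X_H\tau=1$. Any invariant hypersurface through $O$ transverse to $X_H$ can serve as $\{\tau=0\}$. The germ of $Y$ depends only on $P$ and $J(O)$.
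\item \emph{Extremal.} Near $O=\T^r\times\{0\}$ the manifold is $Q_{r,k}$ with $r+k=n$. The map $F$ is $(\eta,e)$ followed by a local diffeomorphism, and $T$ acts as a subtorus of $\T^n$.
\item \emph{Focus-focus.} Near $O=\T^r\times\{0\}$ the manifold is $Q_{r,k}\times\C^2$ with $r+k=d-1$. The map $J$ is a unimodular affine function of $(\eta,e,u)$, and $v=E\circ F$ for a smooth function $E$ with $\partial_yE>0$. This model, with its functions $J$ and $v$, depends only on $P$, $J(O)$ and the hyperplane $\{u=0\}\subset\R^d$.
\end{enumerate}
\end{lemma}

We call any function $E$ arising as in (c) an \emph{Eliasson function} at $O$.

\begin{proof}
Suppose $X_H$ is not tangent to $O$, and let $\tau$ be the flow time from an invariant transverse hypersurface. The flows of $H$ and $\tau$ commute with each other and with $T$, so they split off a factor $\R^2$. The remaining factor $Y$ has dimension $2d$ and is therefore toric. Its germ is determined by its local moment image~\cite{De}, which is a neighborhood of $J(O)$ in $P$ because $J$ is open.

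Otherwise $O$ is a compact singular orbit of the joint flow, and Theorem~\ref{thm:nf} applies. The flows of $J$ are $2\pi$-periodic. Hence the derivatives of $J$ with respect to the $v_j$ vanish, and those with respect to $\eta,e,u$ are integers. So $T$ acts through the torus generated by $(\eta,e,u)$, which has dimension $n-l$. Since the action is effective, $T$ embeds in this torus. Thus $l=0$, which is (b), or $l=1$, which is (c).

In case (c), the symplectomorphisms $(w,-z)$ and $(\bar z,\bar w)$ let us choose the signs of $u$ and $v$ freely. The $e_j$ are the primitive affine functions defining the facets of $P$ through $J(O)$. The choice of $\eta$ is immaterial: a linear change of $\eta$ is realized by an automorphism of $\T^r$, and adding integer combinations of $e$ and $u$ to $\eta$ is realized by a rotation of $\C^k\times\C^2$ depending on the angles of $\T^r$.
\end{proof}

The connectedness statement in the next lemma is also a consequence of~\cite{ST}.

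\begin{lemma}\label{lem:base}
The fibers of $F$ are connected, and
\[
B:=F(M)=\{(x,y)\mid x\in P,\ y_-(x)\leq y\leq y_+(x)\}
\]
for continuous functions $y_\pm$. The set $B$ is a contractible manifold with corners, and $F\colon M\to B$ is open. Let $B^\circ=\{y_-<y<y_+\}$. Then $X=F^{-1}(B^\circ)/T$ is a topological circle bundle over $B^\circ$, oriented by the flow of $H$. Every fiber over $B\setminus B^\circ$ is a single extremal orbit.
\end{lemma}

\begin{proof}
Near an ordinary orbit, $(F,\tau)$ identifies $M/T$ with an open subset of $P\times\R\times\R$. Near a focus-focus orbit, $(F,|z|^2-|w|^2)$ does the same. In both cases the last coordinate increases along the flow of $H$, away from the focus-focus orbits. An extremal orbit is isolated in its fiber. So, modulo $T$, each component of a fiber of $F$ is either an extremal orbit or a circle, and near such a circle $F$ is a trivial circle bundle.

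Near an extremal orbit $O$, the map $(\eta,e)$ sends $J^{-1}(J(O))$, with connected fibers, onto the intersection of $\R^r\times[0,\infty)^k$ with a line through $0$. This line is not contained in $\R^r$, because $dJ$ has rank $r$ along $O$. The intersection is therefore a ray or a point, and $H$ is strictly monotone along it.

It follows that the space of components of level sets of $H$ on the compact connected set $J^{-1}(x)$ is a point or a compact connected one-manifold with boundary. The function $H$ is locally injective on this space, hence injective, and the endpoints are the extremal orbits. The functions $y_\pm$ are continuous because $J$ is proper and open. The other claims follow from the local models.
\end{proof}

The focus-focus orbits form a closed submanifold of $M$. Let $(N_i)_{i\in I}$ be its components; they form a locally finite family. Along $N_i$ we have $u=\pm\ell_i\circ J$ for one primitive function $\ell_i\in\Aff$, unique up to sign. Put $P_i=P\cap\{\ell_i=0\}$. By Lemma~\ref{lem:types}(c), the map $J\colon N_i/T\to P_i$ is a proper local homeomorphism. As $P_i$ is convex, it is a homeomorphism. Hence
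\[
\Gamma_i=F(N_i)\subset B^\circ
\]
is the graph of a smooth function on $P_i$. We call $\{\ell_i=0\}$ a \emph{wall} and put $\Gamma=\bigcup_i\Gamma_i$. For $c\in B$ define the finite sets
\[
I(c)=\{i\mid c\in\Gamma_i\},\qquad I^-(c)=\{i\mid \Gamma_i\text{ has a point vertically and strictly below }c\}.
\]

\subsection{Flows near a focus-focus fiber}\label{ssec:flows}

Over a contractible open subset of $B^\circ$, let $\tX\to X$ be the universal cover. Let $\tM$ be the induced infinite cyclic cover of the corresponding part of $M$. Let $D$ be the deck generator which moves forward along the flow of $H$. The fiber of $\tM$ over a point of $\Gamma$ is an infinite chain in which focus-focus orbits alternate with \emph{arcs}. Each arc is one orbit of the joint flow. In the model, the \emph{incoming} arc of a focus-focus orbit is $\{z=0\}$ and the \emph{outgoing} arc is $\{w=0\}$. Over a point outside $\Gamma$ the fiber is a single arc.

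For a smooth function $f$ on an open subset of $B$, let $\Phi_f$ and $\tPhi_f$ be the time $2\pi$ maps of $f\circ F$ on $M$ and on $\tM$. These maps are additive in $f$, and $F$-preserving symplectomorphisms intertwine them. A generic fiber of $\tM$ is a free orbit of $T\times\R$, so
\begin{equation}\label{eq:kernel}
\tPhi_f=\id\iff f\text{ is locally an element of }\Aff.
\end{equation}

\begin{lemma}\label{lem:transl}
Let $m$ lie on an ordinary or extremal orbit. Let $\psi$ be a germ at $m$ of an $F$-preserving symplectomorphism, and suppose that $\psi(m)$ lies on the orbit of $m$ under the joint flow. Then $\psi=\Phi_f$ near $m$ for some smooth $f$. The same holds in $\tM$, with $\tPhi_f$.
\end{lemma}

\begin{proof}
After composing with a flow we may assume that $\psi(m)=m$. Near $m$ there are coordinates $(\theta,\eta,\xi)\in T^*\R^r\times\C^k$ in which $\psi$ preserves $(\eta,e)$, and hence commutes with their flows. Smooth functions invariant under these flows are smooth functions of $(\eta,e)$~\cite{Sc}. Apply this to $\theta\circ\psi-\theta$, and to $\bar\xi_j\cdot(\xi_j\circ\psi)$, which vanishes where $e_j=0$. We obtain $\psi(\theta,\eta,\xi)=(\theta+\alpha,\eta,e^{\ii\beta_j}\xi_j)$ with $\alpha,\beta$ smooth real functions of $(\eta,e)$. As $\psi$ is symplectic, the one-form on the base with coefficients $(\alpha,\beta)$ is closed. A suitable multiple of a primitive is the required $f$.
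\end{proof}

Using the principal branch of the logarithm, define
\[
K(u,v)=\frac1{2\pi}\operatorname{Re}(\zeta\log\zeta-\zeta),\qquad \zeta=-v+\ii u .
\]
This function is even in $u$, vanishes at $0$, and is locally H\"older of exponent $1/2$. It is smooth off the ray $\{u=0,\ v\geq0\}$. Near the points of this ray other than $0$, the function $K+\frac12|u|$ is smooth. For $u\neq0$ we have
\begin{equation}\label{eq:K}
\partial_vK=-\tfrac1{2\pi}\log|\zeta|,\qquad |dK|\leq C(1+|\log|\zeta||).
\end{equation}
For $j\geq2$ the derivative $d^jK$ extends smoothly from $\{u\neq0\}$ to $\R^2\setminus\{0\}$, and it is homogeneous of degree $1-j$. Flows of functions built from $K$ and $|\ell_i|$ are understood off the walls. By~\eqref{eq:flow}, the time $2\pi$ map of $K(u,v)$ on $\C^2$ is
\begin{equation}\label{eq:mutation}
(z,w)\longmapsto(1/w,\,zw^2).
\end{equation}
This extends to a symplectomorphism $\{w\neq0\}\to\{z\neq0\}$.

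\begin{lemma}\label{lem:pass}
Let $E$ be an Eliasson function at an orbit of $N_i$. For any lift of this orbit, $\tPhi_{K(\ell_i,E)}$ extends to a symplectomorphism between neighborhoods of its incoming and outgoing arcs, and it maps the first arc to the second.
\end{lemma}

\begin{proof}
Let $\delta>0$ be small and write $\delta^2=e^{2\pi\lambda}$. The time $2\pi$ map of $K+\lambda v$ is $(\delta^2/w,\ zw^2/\delta^2)$. Trajectories starting near $(0,\delta)$ stay in the chart of Lemma~\ref{lem:types}(c), since $|z|$ and $|w|$ are monotone along them. This gives the extension near one point of the incoming arc, and the joint flow transports it along the arc.
\end{proof}

\begin{lemma}\label{lem:eliasson}
Let $E$ be an Eliasson function at an orbit of $N_i$. A smooth germ $E'$ is an Eliasson function at this orbit if and only if $E'-E$ is flat along $\Gamma_i$. In that case $K(\ell_i,E')-K(\ell_i,E)$ is smooth and flat along $\Gamma_i$.
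\end{lemma}

\begin{proof}
Use the coordinates $(\eta,e,u,v)$ on the base, with $v=E$, and write $E'=v+\phi$.

Suppose that $E'$ is an Eliasson function. By Lemmas~\ref{lem:pass} and~\ref{lem:transl}, the map $\tPhi_{K(u,v)-K(u,v+\phi)}$ equals $\tPhi_f$ for a smooth $f$. By~\eqref{eq:kernel} and~\eqref{eq:K}, the function
\[
\phi_v\log(u^2+v^2)+(1+\phi_v)\log\frac{u^2+(v+\phi)^2}{u^2+v^2}
\]
is smooth. Fix $(\eta,e)$. The second term is smooth in polar coordinates, up to radius zero. So the first term is too, which forces $\phi_v$ to be flat at $0$. The first term is then smooth in $(u,v)$, and hence so is the second. Thus the Taylor series of $\phi$ is a real series $\hat\phi(u)$, and $u^2+v^2$ divides $u^2+(v+\hat\phi(u))^2$. Setting $v=\pm\ii u$ gives $\hat\phi=0$. As $(\eta,e)$ was arbitrary, $\phi$ is flat along $\Gamma_i$.

Conversely, let $\phi$ be flat along $\Gamma_i$. For $0\leq s\leq1$ consider the $T$-invariant function
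\[
a_s=\frac{\phi}{1+s\phi_v}\log|z|
\]
on the model. It is smooth and flat along $\{zw=0\}$, because $|z|\geq|zw|$ near the orbit. Since $X_v\log|z|=1$, we have $X_{v+s\phi}\,a_s=\phi$. The Hamiltonian isotopy $\psi_s$ of $a_s$ therefore preserves $J$ and satisfies $(v+s\phi)\circ\psi_s=v$. So $E'$ is an Eliasson function.

The last claim follows from $K(u,v+\phi)-K(u,v)=-\frac{\phi}{2\pi}\int_0^1\log|(u,v+s\phi)|\,ds$.
\end{proof}

By a partition of unity we may therefore fix a function $E_i$ near $\Gamma_i$ which is an Eliasson function at every orbit of $N_i$.

\subsection{Polytopes via cutting above the focus-focus values}

\begin{proposition}\label{prop:action}
There is a continuous function $A\colon B\to\R$, unique up to adding an element of $\Aff$, with the following properties.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item Near each $c\in B$ there is a smooth function $S_c$ with
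\begin{equation}\label{eq:A}
A=S_c+\sum_{i\in I(c)}K(\ell_i,E_i)-\frac12\sum_{i\in I^-(c)}|\ell_i|.
\end{equation}
\item $\tPhi_A=D$ over $B^\circ$.
\end{enumerate}
Moreover $\partial_yA>0$ on $B\setminus\Gamma$.
\end{proposition}

\begin{proof}
Let $c\in B^\circ$ and $K_i=K(\ell_i,E_i)$. Apply Lemma~\ref{lem:pass} to the orbits over $c$ in the order in which they occur. We find that $\tPhi_{\sum_{I(c)}K_i}$ extends smoothly near an arc and maps that arc to its image under $D$. This is also true if $I(c)$ is empty. By Lemma~\ref{lem:transl} there is a smooth $S$ such that $A_0=S+\sum_{I(c)}K_i$ satisfies $\tPhi_{A_0}=D$ near one point of the arc. The identity then holds on all nearby fibers off the walls, since each of them is one orbit of the joint flow.

For $c\notin B^\circ$, use Lemma~\ref{lem:types}(b) to complete $J$ to a moment map $(J,A_0\circ F)$ of the $\T^n$-action, with $\partial_yA_0>0$. Again $\tPhi_{A_0}=D$.

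In both cases $A=A_0-\sum_{I^-(c)}\ell_i^+$ satisfies (2), and it satisfies~\eqref{eq:A} at $c$. By the behavior of $K$ along its ray, it satisfies~\eqref{eq:A} at all nearby points as well. Two local solutions differ by a smooth function, and so locally by an element of $\Aff$, by~\eqref{eq:kernel}. As $B$ is simply connected, they can be patched together. Finally, on $B^\circ\setminus\Gamma$ the number $2\pi\,\partial_yA$ is the period of the flow of $H$ on the fiber of $X$, so it is positive.
\end{proof}

The map $\A=(x,A)$ is injective and proper. It is therefore a homeomorphism from $B$ onto a closed set $\Delta\subset\R^n$. We call the sets $\Sigma_i=\A(\Gamma_i)$ the \emph{sheets}, and we put $\Sigma=\bigcup_i\Sigma_i$ and $\Delta^\circ=\A(B^\circ)$. The sets $I(b)$ and $I^-(b)$, for $b\in\Delta$, are defined as before. Put
\[
\mathsf t_b(x,y)=\Big(x,\ y+\sum_{i\in I^-(b)}\ell_i^+(x)\Big).
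\]
A set is \emph{Delzant at} a point $p$ if near $p$ it coincides with $p+L(\R^r\times[0,\infty)^{n-r})$ for some $r$ and some $L\in\mathrm{GL}(n,\Z)$.

\begin{lemma}\label{lem:convex}
For every $b\in\Delta$, the set $\mathsf t_b(\Delta)$ is Delzant at $\mathsf t_b(b)$. The set $\Delta$ is convex and locally polyhedral.
\end{lemma}

\begin{proof}
Near a point of $\Delta^\circ$, both $\Delta$ and $\mathsf t_b(\Delta)$ coincide with $P\times\R$, which is Delzant there by Lemma~\ref{lem:types}(a). At the other points, $\mathsf t_b\circ\A\circ F$ is the moment map of the $\T^n$-action near an extremal orbit. This proves the first claim.

On the lower boundary $I^-(b)$ is empty, so $\Delta$ is locally a convex cone. At the remaining points of the upper boundary, $\Delta$ is locally $\{x\in P,\ y\leq h(x)-\sum_{I^-(b)}\ell_i^+(x)\}$ with $h$ concave and piecewise affine. Thus $\Delta$ is closed, connected and locally convex. It is convex by the Tietze--Nakajima theorem~\cite{BK}.
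\end{proof}

\subsection{Taylor expansions at focus-focus values}

\begin{definition}\label{def:taylor}
Let $c\in\Gamma$, $b=\A(c)$ and $i,j\in I(b)$. Use the coordinates $(x-\pi(c),E_i)$ near $c$. The \emph{action series} $\mathsf s^b_i$ and the \emph{transition series} $\mathsf g^b_{ij}$ are the Taylor series at $c$ of $S_c$ and of $E_j$, respectively, in these coordinates.
\end{definition}

These are formal power series in $n$ variables. By Lemma~\ref{lem:eliasson} they do not depend on the choice of Eliasson functions. Replacing $A$ by $A+f$, with $f\in\Aff$, adds the Taylor series of $f$ at $\pi(b)$ to each $\mathsf s_i^b$.

\subsection{Winding numbers}

The set $\Delta^\circ$ is convex, so $B^\circ$ is contractible and $\tX$ is defined over all of $B^\circ$. Its fibers are oriented lines. Each $N_i/T$ is a section of $X$ over the contractible set $\Gamma_i$, and we choose a lift $\sigma_i\colon\Gamma_i\to\tX$ of it. For $i\neq j$ and $b=\A(c)\in\Sigma_i\cap\Sigma_j$, define the integer $\kappa_{ij}(b)$ by
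\begin{equation}\label{eq:winding}
D^{\kappa_{ij}(b)}\sigma_i(c)<\sigma_j(c)<D^{\kappa_{ij}(b)+1}\sigma_i(c).
\end{equation}
The function $\kappa_{ij}$ is locally constant, because $N_i$ and $N_j$ are disjoint. Other lifts replace it by $\kappa_{ij}+m_j-m_i$, for some integers $m_i$.

\medskip\noindent\emph{Conclusion:} from a semitoric system, a choice of $A$ and a choice of lifts, we have obtained a convex set $\Delta$, sheets $\Sigma_i$, series $\mathsf s^b_i$ and $\mathsf g^b_{ij}$, and functions $\kappa_{ij}$.

\section{The complete semitoric invariant}\label{sec:invariant}

We now describe these data without reference to a system.

\begin{definition}\label{def:marked}
A \emph{marked polytope} is a set $\Delta\subset\R^n$ with a locally finite family of subsets $(\Sigma_i)_{i\in I}$, repetitions allowed, such that the following hold.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $\Delta$ is closed, convex and locally polyhedral, it has nonempty interior, and $\pi|_\Delta$ is proper. We put $P=\pi(\Delta)$, and we let $\Delta^\circ$ be the set of points interior to a nontrivial vertical segment of $\Delta$.
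\item Each $\Sigma_i$ lies in $\Delta^\circ$ and is the graph of a continuous function on a nonempty set $P_i=P\cap\{\ell_i=0\}$, where $\ell_i\in\Aff$. At each point of $P_i$, the covector $d\ell_i$ and the primitive normals of the facets of $P$ through that point form part of a basis of $\Z^d$.
\item For every $b\in\Delta$, the set $\mathsf t_b(\Delta)$ is Delzant at $\mathsf t_b(b)$.
\end{enumerate}
\end{definition}

\begin{definition}\label{def:chart}
A \emph{chart} of a marked polytope consists of a homeomorphism $\A=(x,A)$ from an $n$-dimensional submanifold with corners of $\R^n$ onto an open subset of $\Delta$, and smooth functions $E_i$ defined near $\Gamma_i=\A^{-1}(\Sigma_i)$. We require that
\begin{itemize}
\item $\partial_yE_i>0$ and $\Gamma_i=\{\ell_i=E_i=0\}$;
\item $A$ has the form~\eqref{eq:A} near every point, and $\partial_yA>0$ off $\Gamma=\bigcup_i\Gamma_i$.
\end{itemize}
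A chart has Taylor series as in Definition~\ref{def:taylor}. A \emph{Taylor labeling} is a family of formal series $(\mathsf s^b_i,\mathsf g^b_{ij})_{b\in\Sigma,\ i,j\in I(b)}$ which, near each point of $\Sigma$, is the family of Taylor series of some chart.
\end{definition}

The condition on a labeling is local, and charts are easy to write down. Take any smooth functions $S_c$ and $E_i$ with $E_i(c)=0$ and $\partial_yE_i>0$, and define $A$ near $c$ by~\eqref{eq:A}. Then $\partial_yA>0$ near $c$, by~\eqref{eq:K}. The only constraint is that $\A$ send $\{\ell_i=E_i=0\}$ to $\Sigma_i$.

\begin{definition}
A \emph{winding function} is a family of locally constant functions $\kappa_{ij}\colon\Sigma_i\cap\Sigma_j\to\Z$, for $i\neq j$, with the following property. For each $b\in\Sigma$ there are real numbers $(\theta_i)_{i\in I(b)}$, distinct modulo $\Z$, such that $\kappa_{ij}(b)=\lfloor\theta_j-\theta_i\rfloor$. A \emph{winding class} is a winding function modulo the changes $\kappa_{ij}\mapsto\kappa_{ij}+m_j-m_i$, where $(m_i)\in\Z^I$.
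\end{definition}

\begin{definition}\label{def:labeled}
A \emph{labeled semitoric polytope} is a marked polytope with a Taylor labeling and a winding class, taken up to bijections of the index set and up to the action of $\Aff$. Here $f\in\Aff$ acts on $\R^n$ by $(x,y)\mapsto(x,y+f(x))$, adds its Taylor series to the action series, and leaves the other labels unchanged.
\end{definition}

\begin{proposition}\label{prop:welldef}
The data of Section~\ref{sec:prelim} define a labeled semitoric polytope, which depends only on the isomorphism class of the system. We call it the \emph{complete semitoric invariant}.
\end{proposition}

\begin{proof}
Definition~\ref{def:marked} holds by Lemmas~\ref{lem:types}(c) and~\ref{lem:convex}. By Proposition~\ref{prop:action}, $\A\colon B\to\Delta$ is a chart. A coordinate on the fiber of $\tX$ in which $D$ is translation by $1$ provides the numbers $\theta_i$. The choices made in Section~\ref{sec:prelim} are exactly those divided out in Definition~\ref{def:labeled}. Finally, an isomorphism transports the $N_i$, the Eliasson functions, the oriented bundle $X$, and hence also $A$.
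\end{proof}

\section{The Taylor series determine the smooth structure}\label{sec:rigid}

\begin{proposition}\label{prop:rigid}
Let $(\A,E_i)$ and $(\A',E_i')$ be charts of a marked polytope with the same image. Suppose they have the same Taylor series at every point of $\Sigma$ in that image. Then $G=\A'^{-1}\circ\A$ is a diffeomorphism of the form $(x,g)$ with $\partial_yg>0$, and $E_i'\circ G-E_i$ is flat along $\Gamma_i$.
\end{proposition}

The hypothesis is pointwise, and it gives no control on its own as two sheets approach each other. We gain that control from the logarithmic growth of $\partial_yA$.

\begin{proof}
The terms $|\ell_i|$ in~\eqref{eq:A} are the same for both charts, and they cancel from the identity $A'\circ G=A$. So the claim holds off $\Gamma$, by the inverse function theorem. Fix a point of $\Gamma$, take it and its image under $G$ to be the origin, and discard those terms. Then
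\[
A=S+\sum_{i=1}^mK(Z_i),\qquad A'=S'+\sum_{i=1}^mK(Z'_i),
\]
where $Z_i=(\ell_i,E_i)$ and $Z_i'=(\ell_i,E_i')$. Put
\[
\rho_i=|Z_i|,\qquad \rho=\min_i\rho_i,\qquad L=\log(1/\rho),
\]
and likewise for the second chart. Define smooth maps $G_i=(x,g_i)$ by $E_i'\circ G_i=E_i$.

By Definition~\ref{def:marked}(2), no $\ell_i$ vanishes identically on the smallest face of $P$ through $0$. So there are linear coordinates $x=(s,t)$ in which $P$ is locally the product of the $s$-axis with a set $\R^a\times[0,\infty)^k$, and in which $\partial_s\ell_i\neq0$ for all $i$. We work in the box $\mathcal R\subset P\times\R$ given by $|s|,|y|\leq\varepsilon$ and $|t|_\infty\leq\varepsilon'$, where $\varepsilon'\ll\varepsilon\ll1$. Each square $\mathcal R_t=\mathcal R\cap\{t=\mathrm{const}\}$ meets each $\Gamma_i$ in exactly one point $p_i(t)$. On $\mathcal R_t$ we have $\rho_i\asymp|\cdot-p_i(t)|$. Here $\asymp$ means that the ratio is bounded above and below. Constants are independent of $t$ except in Step 2. Off the walls,~\eqref{eq:K} gives
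\begin{equation}\label{eq:dA}
|dA|\leq CL,\qquad \partial_yA\geq L/C\geq1,
\end{equation}
and likewise for $A'$.

We shall twice use the following consequence of Taylor's formula. On a cube of side $h$,
\begin{equation}\label{eq:interp}
\sup|d^j\phi|\leq C_j\big(h^{-j}\sup|\phi|+h\sup|d^{j+1}\phi|\big).
\end{equation}

\smallskip\noindent\emph{Step 1: first estimates.}
Since $\partial_yA'\geq1$, we have
\[
|g(p)-g(q)|\leq|A(p)-A(q)|+|A'(\pi(q),g(q))-A'(\pi(p),g(q))|\leq C|p-q|^{1/2}.
\]
So $G$ is H\"older, and by symmetry so is $G^{-1}$. As $G(\Gamma_i)=\Gamma_i'$, it follows that $L'\circ G\asymp L$. Off the walls,
\begin{equation}\label{eq:dg}
dg=\frac{dA-(\partial_xA'\circ G)\,dx}{\partial_yA'\circ G},
\end{equation}
and this is bounded by~\eqref{eq:dA}. Hence $G$ is Lipschitz, and so is $G^{-1}$. Therefore $\rho_i'\circ G\asymp\rho_i$. Differentiating~\eqref{eq:dg} repeatedly, we find exponents $N_j$ such that
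\begin{equation}\label{eq:tempered}
|d^jg|\leq C_j\rho^{-N_j}\quad\text{on }\mathcal R\setminus\Gamma.
\end{equation}

\smallskip\noindent\emph{Step 2: $g$ is smooth on each square.}
Fix $t$ and $i$, and let $p=p_i(t)$. The Taylor series of the two charts agree at $\A(p)$. This means that $S'_{G(p)}\circ G_i-S_p$, and $E_j'\circ G_i-E_j$ for $j\in I(p)$, are flat at $p$. As $K$ is H\"older, $A'\circ G_i-A$ vanishes to infinite order at $p$. So does $g-g_i$, because $|g-g_i|\leq|A-A'\circ G_i|$.

Near $p$ in $\mathcal R_t$ we have $\rho\asymp|\cdot-p|$. Apply~\eqref{eq:interp} to $g-g_i$ on squares in $\mathcal R_t$ whose side is a high power of $\rho$, and use~\eqref{eq:tempered}. This shows that all derivatives of $(g-g_i)|_{\mathcal R_t}$ vanish to infinite order at $p$. Thus $g|_{\mathcal R_t}$ is smooth, and $(g-g_i)|_{\mathcal R_t}$ is flat at $p_i(t)$ for every $i$.

\smallskip\noindent\emph{Step 3: bounds uniform in $t$.}
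Write $\nabla$ for differentiation in $(s,y)$. We prove by induction that $\nabla^jg$ is bounded on $\mathcal R$. The case $j=1$ follows from Step 1. Let $j\geq2$, and put
\[
\mu=\max_{\mathcal R_t}|\nabla^jg|,
\]
which is finite by Step 2. Let $W_i=Z_i'\circ G$, so that $|W_i|\asymp\rho_i$. By the induction hypothesis, the derivatives $\nabla^lW_i$ with $l<j$ are bounded, and $|\nabla^jW_i|\leq C(1+\mu)$. On $\mathcal R_t$ the difference $W_i-Z_i$ is flat at $p_i(t)$. Taylor's formula therefore gives
\begin{equation}\label{eq:flatbound}
|\nabla^l(W_i-Z_i)|\leq C(1+\mu)\rho_i^{\,j-l},\qquad0\leq l\leq j.
\end{equation}
Off the walls, apply $\nabla^j$ to the identity
\[
S'\circ G-S+\sum_i\big(K(W_i)-K(Z_i)\big)=0.
\]
The terms containing $\nabla^jg$ add up to $(\partial_yA'\circ G)\nabla^jg$. The other terms that involve $S$, $S'$ or only first derivatives of $K$ are $O(L)$. The remaining terms come in pairs
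\[
d^lK(W_i)\big[\nabla^{j_1}W_i,\dots,\nabla^{j_l}W_i\big]-d^lK(Z_i)\big[\nabla^{j_1}Z_i,\dots,\nabla^{j_l}Z_i\big],
\]
with $2\leq l\leq j$ and $1\leq j_\nu\leq j-l+1$. By the homogeneity of $d^lK$ and by~\eqref{eq:flatbound}, such a pair is bounded by
\[
C\rho_i^{-l}|W_i-Z_i|+C\rho_i^{1-l}\max_\nu|\nabla^{j_\nu}(W_i-Z_i)|\leq C(1+\mu).
\]
Dividing by $\partial_yA'\circ G\geq L/C$, we obtain
\[
|\nabla^jg|\leq C_0+C_0\,\frac{1+\mu}{L}
\]
off the walls, and by continuity on $\mathcal R_t\setminus\Gamma$. Where $L\geq2C_0$, the right side is at most $C_0+(1+\mu)/2$. Where $L\leq2C_0$, inequality~\eqref{eq:tempered} bounds $|\nabla^jg|$ independently of $t$. Hence $\mu\leq C+\mu/2$. Since $\mu$ is finite, $\mu\leq2C$.

\smallskip\noindent\emph{Step 4: conclusion.}
By Steps 2 and 3 and Taylor's formula,
\begin{equation}\label{eq:uniform}
|g-g_i|\leq C_N\rho_i^N\quad\text{on }\mathcal R,\text{ for all }i\text{ and }N.
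\end{equation}
Given $p\notin\Gamma$, choose $i$ with $\rho_i(p)=\rho(p)$. Apply~\eqref{eq:interp} to $g-g_i$, now in all $n$ variables, on a cube in $\mathcal R$ which contains $p$ and whose side is a high power of $\rho(p)$. By~\eqref{eq:tempered} and~\eqref{eq:uniform}, $d^jg(p)$ is bounded independently of $p$.

So every derivative of $g$ is bounded on $\mathcal R\setminus\Gamma$. Since $\Gamma$ has codimension two, almost every segment avoids it. The derivatives are therefore Lipschitz, and $g$ is smooth on $\mathcal R$. By~\eqref{eq:uniform}, $g-g_i$ is flat along $\Gamma_i$. In particular $\partial_yg>0$ there.
\end{proof}

\section{Classification}\label{sec:class}

\subsection{Realizations over the base}

Fix a marked polytope with a Taylor labeling and a winding function $\kappa$.

\begin{lemma}\label{lem:globalchart}
There is a chart $\A\colon B\to\Delta$, with image all of $\Delta$, which induces the Taylor labeling.
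\end{lemma}

\begin{proof}
Near $b\in\Sigma$ a chart inducing the labeling exists by definition. Near $b\notin\Sigma$, the inverse of $\mathsf t_b$ is a chart. By Proposition~\ref{prop:rigid}, these charts form a smooth atlas on $\Delta$, and its transition maps preserve $x$ and the vertical orientation.

For $b\in\Delta$, let $y_b$ be the last coordinate in a chart, normalized by $y_b(b)=0$. Let $\beta$ be a smooth nondecreasing function with $\beta'(0)>0$ which equals $\pm1$ outside a small interval. Over a small neighborhood of $\pi(b)$, extend $\beta(y_b)$ by the constants $\pm1$ along the vertical segments of $\Delta$. Multiplying by a bump function of $x$ gives a smooth function on $\Delta$ whose vertical derivative is nonnegative, and positive at $b$.

Since $\pi|_\Delta$ is proper, some locally finite sum $y$ of such functions has positive vertical derivative everywhere. Then $(x,y)$ embeds $\Delta$ as a closed subset $B\subset\R^n$, and we let $\A$ be the inverse map. The local functions $E_i$ agree up to functions flat along $\Gamma_i$, so they can be patched by a partition of unity.
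\end{proof}

Fix such a chart and put $B^\circ=\A^{-1}(\Delta^\circ)$. Call an open set $U\subset B$ \emph{convex} if $\A(U)$ is convex. If $U$ is convex and nonempty, then $U$ and $U\cap B^\circ$ are contractible.

\begin{definition}\label{def:real}
A \emph{realization} over an open set $U\subset B$ consists of the following.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item A Hamiltonian $T$-manifold of dimension $2n$ with moment map $J$, and an invariant function $H$, such that $F=(J,H)$ is a proper open map onto $U$ with connected fibers. All orbits are as in Lemma~\ref{lem:types}, and the extremal ones are those over $U\setminus B^\circ$.
\item An infinite cyclic cover $\tX$ of $X=F^{-1}(U\cap B^\circ)/T$ which is universal on each fiber and satisfies $\tPhi_A=D$.
\item Continuous sections $\sigma_i\colon\Gamma_i\cap U\to\tX$ satisfying~\eqref{eq:winding}, whose projections are exactly the focus-focus orbits. The orbit given by $\sigma_i(c)$ has wall $\{\ell_i=0\}$ and Eliasson function $E_i$.
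\end{enumerate}
An \emph{isomorphism} of realizations is an $F$-preserving symplectomorphism together with a lift to the covers which commutes with $D$ and matches the sections $\sigma_i$.
\end{definition}

Section~\ref{ssec:flows} applies to realizations without change. Let $\G$ be the quotient of the sheaf of smooth functions on $B$ by the constant sheaf $\Aff$. The sheaf of smooth functions is fine, so
\begin{equation}\label{eq:vanish}
H^p(U,\G)\cong H^{p+1}(U,\Aff)=0\qquad\text{for }U\text{ convex and }p\geq1.
\end{equation}

\begin{lemma}\label{lem:aut}
The map $f\mapsto(\Phi_f,\tPhi_f)$ identifies $\G$ with the sheaf of automorphisms of any realization. Isomorphisms of realizations respect this identification.
\end{lemma}

\begin{proof}
The flow of $f\circ F$ preserves each focus-focus orbit, so its lift fixes the $\sigma_i$. The kernel is $\Aff$ by~\eqref{eq:kernel}. It remains to show that an automorphism $(\psi,\tilde\psi)$ has this form near each point $c$.

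Let $c\in B^\circ$. Then $\tilde\psi$ preserves each arc over $c$, since either there is only one arc, or $\tilde\psi$ fixes all the lifted focus-focus orbits. By Lemma~\ref{lem:transl}, $\tilde\psi=\tPhi_f$ near a point of an arc. The equality extends to the nearby fibers off $\Gamma$, which are single orbits of the joint flow. By density it extends to all nearby fibers.

For $c\notin B^\circ$ the same argument gives $\psi=\Phi_f$ over a convex neighborhood of $c$. Then $\tilde\psi=D^m\tPhi_f$ for some $m\in\Z$. The function $A_0=A+\sum_{I^-(c)}\ell_i^+$ is smooth near $c$, with $\Phi_{A_0}=\id$ and $\tPhi_{A_0}=D$. So $f+mA_0$ is the required function.
\end{proof}

\subsection{Uniqueness}

\begin{lemma}\label{lem:iso}
Any two realizations over a convex set $U$ are isomorphic.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:aut} and~\eqref{eq:vanish} with $p=1$, it suffices to find an isomorphism near each $c\in U$.

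Suppose $c\notin B^\circ$. Near the fiber over $c$, both realizations are toric with moment map $(J,A_0\circ F)$, where $A_0$ is as in the previous proof. The moment images agree, so they are isomorphic near this fiber~\cite{De}. Over a convex neighborhood both covers are universal, so the isomorphism lifts.

Now let $c\in B^\circ$. By~\eqref{eq:winding}, the numbers $\kappa_{ij}(\A(c))$ determine the order of the orbits $D^m\sigma_i(c)$ along the fiber. So the chains over $c$ in $\tM$ and $\tM'$ correspond to each other. Choose $T$-orbits on two corresponding arcs. By Lemma~\ref{lem:types}(a), they have neighborhoods isomorphic to the same model $Y\times\R^2$.

Let $U'$ be a small neighborhood of $c$. Over $U'\setminus\Gamma$, each fiber of $\tM$ or $\tM'$ is swept out freely from one $T$-orbit by the flow of $H$. So this flow extends the identification to an $F$-preserving symplectomorphism $\tilde\psi$ over $U'\setminus\Gamma$. It also extends it to a neighborhood of the chosen arc. The map $\tilde\psi$ commutes with $D$, because $D=\tPhi_A$ on both sides.

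Suppose that $\tilde\psi$ extends near the incoming arc of a focus-focus orbit $O$, and maps it to the incoming arc of the corresponding orbit $O'$. These two orbits have the same wall and the same Eliasson function. So Lemma~\ref{lem:types}(c) gives an $F$-preserving symplectomorphism $\psi_O$ from a neighborhood $\Omega$ of $O$ to a neighborhood of $O'$. We take $\Omega$ of the form $\{|z|,|w|<\delta\}$ over a neighborhood of $c$, so that $F|_\Omega$ has connected fibers.

By Lemma~\ref{lem:transl}, $\tilde\psi=\tPhi_f\circ\psi_O$ near a point of the incoming arc in $\Omega$, for some smooth $f$. Both sides intertwine the Hamiltonian vector fields of $F$. Hence they agree on the entire fibers of $F|_\Omega$ over points outside $\Gamma$ and close to $c$. Thus $\tPhi_f\circ\psi_O$ extends $\tilde\psi$ across $O$. It matches the sections through $O$ and $O'$, and it maps the outgoing arc to the outgoing arc. The joint flow then extends $\tilde\psi$ along that arc.

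After $|I(c)|$ such steps we have covered a fundamental domain for $D$ in the fiber. The extensions agree on overlaps by density, and the inverse of $\tilde\psi$ extends in the same way. Since $F$ is proper, we obtain an isomorphism over a neighborhood of $c$.
\end{proof}

\begin{proposition}\label{prop:unique}
Two semitoric systems with the same complete semitoric invariant are isomorphic.
\end{proposition}

\begin{proof}
Choose the index sets, the functions $A,A'$ and the lifts so that the two systems have the same marked polytope, Taylor labeling and winding function. By Proposition~\ref{prop:rigid}, $G=\A'^{-1}\circ\A$ is a diffeomorphism $(x,g)$ with $\partial_yg>0$. Replace $F$ by $G\circ F$, which gives an isomorphic system. Now $B=B'$ and $A=A'$, and $E_i-E_i'$ is flat along $\Gamma_i$. By Lemma~\ref{lem:eliasson} we may take $E_i=E_i'$. Both systems are then realizations over $B$ of the same data, and Lemma~\ref{lem:iso} applies.
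\end{proof}

\subsection{Existence}

\begin{lemma}\label{lem:localex}
Every $c\in B$ has a neighborhood over which a realization exists.
\end{lemma}

\begin{proof}
Let $b=\A(c)$, and suppose first that $c\notin\Gamma$. Then $\mathsf t_b\circ\A$ is a diffeomorphism from a convex neighborhood $U$ of $c$ onto an open subset of a Delzant cone. Take the part of the toric model $Q_{r,k}$ of this cone lying over that subset. Let $F$ be its moment map followed by $(\mathsf t_b\circ\A)^{-1}$. A fiber is a single $T$-orbit exactly when its value lies on a non-vertical facet, that is, outside $B^\circ$. Over $B^\circ$ the circle $\T^n/T$ acts freely on $X$. So the universal cover of $X$ satisfies $\tPhi_A=D$, and we have a realization.

Now let $c\in\Gamma$. Choose numbers $\theta_i$ with $\kappa_{ij}(b)=\lfloor\theta_j-\theta_i\rfloor$, and number $I(c)=\{1,\dots,m\}$ by increasing fractional part of $\theta_i$. Near $c$ write
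\[
A=\sum_{i=1}^m(K_i+S_i)-\sum_{j\in I^-(c)}\ell_j^+,\qquad K_i=K(\ell_i,E_i),
\]
where $S_1$ is smooth and $S_i=0$ for $i>1$.

By Definition~\ref{def:marked}(2), there is a model $Q_i=Q_{r,k}\times\C^2$ as in Lemma~\ref{lem:types}(c) for the data $P$, $\pi(c)$ and $u=\ell_i$. Let $U$ be a small neighborhood of $c$. Restrict $Q_i$ to the set where $(J,v)\in(x,E_i)(U)$, and define $F\colon Q_i\to U$ by $(x,E_i)\circ F=(J,v)$. By~\eqref{eq:mutation}, the map $\Phi_{K_i+S_i}$ extends to a symplectomorphism $\chi_i\colon\{w\neq0\}\to\{z\neq0\}$. It maps $\{|w|=1\}$ onto $\{|z|=\lambda_i\}$, where $\lambda_i=\exp(2\pi\,\partial_vS_i)$ is regarded as a function on $Q_i$. Shrink $U$ so that $|zw|<\lambda_i$, and put
\[
R_i=\{|w|\leq1,\ |z|\leq\lambda_i\}\subset Q_i .
\]
This is a manifold with two disjoint boundary parts, $\partial^-R_i=\{|w|=1\}$ and $\partial^+R_i=\chi_i(\partial^-R_i)$. The flow of $H$ enters through the first and leaves through the second. The map $F\colon R_i\to U$ is proper and has connected fibers.

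The part of $\partial^-R_i$ over $c$ is one ordinary orbit. After shrinking $U$, Lemma~\ref{lem:types}(a) gives $F$-preserving symplectomorphisms $\iota_i$ from a neighborhood of $\{\tau=0\}$ in $(Y\times\R^2)|_U$ onto a neighborhood of $\partial^-R_i$ in $Q_i$, sending $\{\tau=0\}$ to $\partial^-R_i$. The manifold $Y$ is the same for all $i$. Glue $\partial^+R_i$ to $\partial^-R_{i+1}$, with indices modulo $m$, by the symplectomorphism $\iota_{i+1}\circ\iota_i^{-1}\circ\chi_i^{-1}$ of their neighborhoods. The result satisfies Definition~\ref{def:real}(1).

For $p\in\{\tau=0\}$ off the walls, the flow of $K_i+S_i$ carries $\iota_i(p)$ across $R_i$ to $\iota_{i+1}(p)$ in time $2\pi$. Composing these flows shows that $\tPhi_A=D$ on the cover which unwinds the cycle $R_1,\dots,R_m$. Let $\sigma_1^0,\dots,\sigma_m^0$ be the lifts of the focus-focus loci to consecutive copies of $R_1,\dots,R_m$, and put $\sigma_i=D^{\lfloor\theta_i\rfloor}\sigma_i^0$. Then~\eqref{eq:winding} holds at $c$. It also holds near $c$, because the $\kappa_{ij}$ are locally constant.
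\end{proof}

\begin{proposition}\label{prop:exist}
Every labeled semitoric polytope is the complete semitoric invariant of a semitoric system.
\end{proposition}

\begin{proof}
Choose a representative and a chart as in Lemma~\ref{lem:globalchart}. By Lemma~\ref{lem:localex}, there is a locally finite cover of $B$ by convex sets $U_\alpha$ which carry realizations $M_\alpha$. Finite intersections of these sets are convex. So Lemma~\ref{lem:iso} gives isomorphisms $\psi_{\alpha\beta}=\psi_{\beta\alpha}^{-1}$ from $M_\beta$ to $M_\alpha$ over $U_\alpha\cap U_\beta$.

By Lemma~\ref{lem:aut}, the compositions $\psi_{\alpha\beta}\psi_{\beta\gamma}\psi_{\gamma\alpha}$ form a \v Cech $2$-cocycle with values in the abelian sheaf $\G$. By~\eqref{eq:vanish} and Leray's theorem, this cocycle is a coboundary. We can therefore correct the $\psi_{\alpha\beta}$ so that they satisfy the cocycle condition.

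Gluing produces a realization $M$ over $B$. It is Hausdorff, because we glue along full preimages of open subsets of $B$. It is connected, because $B$ and the fibers of $F$ are. The map $J$ is proper, because $F\colon M\to B$ and $\pi|_B$ are. The local models show that the action is effective and that the singularities are non-degenerate without hyperbolic blocks. Thus $M$ is a semitoric system.

By Definition~\ref{def:real}, the components of its focus-focus locus are indexed by $I$, and the $E_i$ are Eliasson functions. Moreover $A$ satisfies Proposition~\ref{prop:action}, and the winding function is $\kappa$. So $M$ has the prescribed invariant.
\end{proof}

\subsection{Classification}

Propositions~\ref{prop:welldef}, \ref{prop:unique} and~\ref{prop:exist} together prove our main result.

\begin{theorem}\label{thm:main}
For every $n\geq2$, the complete semitoric invariant is a bijection from the set of isomorphism classes of semitoric systems of dimension $2n$ to the set of labeled semitoric polytopes in $\R^n$.
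\end{theorem}

Since $F$ is proper, the manifold is compact exactly when the polytope is.

\section{The winding class and special cases}\label{sec:special}

A winding class determines a cyclic order on each set $I(b)$, namely that of the $\theta_i$ in $\R/\Z$. For a system, this is the order of the pinches along the fiber. The rest of the information in the winding class is cohomological.

\begin{proposition}\label{prop:torsor}
On a given marked polytope, the winding classes which induce given cyclic orders form either the empty set or a torsor under the sheaf cohomology group $H^1(\Sigma;\Z)$.
\end{proposition}

\begin{proof}
Two winding functions induce the same cyclic order at $b$ exactly when their difference at $b$ has the form $m_j-m_i$. Adding such a difference to a winding function preserves its defining property at $b$. So the possible differences are the locally constant \v Cech $1$-cocycles of the locally finite closed cover $(\Sigma_i)$ of $\Sigma$. Passing to winding classes divides by the coboundaries. Each $\Sigma_i$ is homeomorphic to a convex set, so $H^1(\Sigma_i;\Z)=0$. Hence the first cohomology of this cover is $H^1(\Sigma;\Z)$ \cite[II.5.2]{Go}.
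\end{proof}

Suppose now that any two sheets are disjoint or equal. This holds whenever $n=2$, and in any dimension for systems with at most one focus-focus orbit in each fiber. Choose the signs of the $\ell_j$ so that they are all nonpositive at one point of $P$. Let $\phi_i$ be the sum of the $\ell_j^+$ over those $j$ which lie in $I^-(b)$ for some $b\in\Sigma_i$. With our choice of signs, this sum is locally finite on $P$.

\begin{corollary}\label{cor:free}
Suppose that any two sheets are disjoint or equal. Then a Taylor labeling and a winding class amount to the following free choices, for each maximal group of $m$ equal sheets, with a chosen member $\Sigma_i$:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item a series $\mathsf s\in C^\infty(P_i)[[u,v]]$ such that $\Sigma_i$ is the graph of $\mathsf s(0,0)-\phi_i$;
\item $m-1$ series in $C^\infty(P_i)[[u,v]]$ with zero constant term and positive coefficient of $v$;
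\item a cyclic order of the $m$ sheets.
\end{enumerate}
\end{corollary}

\begin{proof}
If $\Sigma_j$ lies below $\Sigma_i$ over one point, then it does so over all of the convex set $P_i\cap P_j$. So in any chart the function
\[
A+\phi_i-\sum_{j:\,\Sigma_j=\Sigma_i}K(\ell_j,E_j)
\]
is smooth near $\Gamma_i$. It differs from each $S_c$ by a function of $x$ determined by the marked polytope.

Fix a projection onto the wall of $\Sigma_i$. Expand this function, and the other $m-1$ functions $E_j$, in powers of $u=\ell_i$ and $v=E_i$. This gives (1) and (2). These expansions determine the Taylor series at all points of $\Sigma_i$, and conversely. By Borel's lemma, all choices come from charts. Finally, $\Sigma$ is a disjoint union of contractible sets, so Proposition~\ref{prop:torsor} gives (3).
\end{proof}

\begin{remark}
For $n=2$ each $P_i$ is a point, and Corollary~\ref{cor:free} gives one action series, $m-1$ transition series and a cyclic order at each marked point. These are the labels of~\cite{PPT}, for the representatives with all cuts pointing upward. The action series differ by a factor $2\pi$ and a shift of the coefficient of $u$, because the function $K_+$ used there is $2\pi K+\frac\pi2u$. So Theorem~\ref{thm:main} contains the classifications of~\cite{PVN09,PVN11,PPT}.
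\end{remark}

\section{Example}\label{sec:example}

\begin{proposition}
There are infinitely many pairwise non-isomorphic compact semitoric systems of dimension six with the same marked polytope, Taylor labeling and cyclic orders. Any two of them are isomorphic over a neighborhood of each value of $J$.
\end{proposition}

\begin{proof}
Let $n=3$, write $x=(u,t)$, and put
\[
\Delta=\{(u,t,y)\mid 0\leq t\leq1,\ 0\leq y\leq2-|u|\},\qquad \ell_1=\ell_2=u.
\]
Choose a smooth function $\varepsilon\colon[0,1]\to(-\frac1{10},\frac1{10})$ with exactly two zeros $t_1,t_2$. On the set $\{|u|,|y|<\frac15,\ 0\leq t\leq1\}$ define
\[
E_1=y,\qquad E_2=y-\varepsilon(t),\qquad A=1+K(u,E_1)+K(u,E_2).
\]
There $|K|<\frac13$, and $\partial_yA>0$ by~\eqref{eq:K}. So $\A=(x,A)$ is an open embedding into $\Delta^\circ$. Let $\Sigma_i=\A(\{u=E_i=0\})$.

Along the ridge $\{u=0,\ y=2\}$ we have $I^-(b)=\{1,2\}$, and $\mathsf t_b$ straightens the roof to $y=2+u$. At all other points $\Delta$ is already Delzant, and so is $\mathsf t_b(\Delta)$. Hence we have a marked polytope. The map $\A$ is a chart, and it defines a Taylor labeling.

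The two sheets meet in two points $b_1,b_2$, lying over $t_1,t_2$. For each integer $\nu\geq0$ define a winding function by
\[
\kappa_{12}(b_1)=0,\qquad\kappa_{12}(b_2)=\nu,\qquad\kappa_{21}=-1-\kappa_{12}.
\]
Theorem~\ref{thm:main} gives a compact system $M_\nu$. The number $|\kappa_{12}(b_1)-\kappa_{12}(b_2)|$ is unchanged by a change of lifts, by exchanging the sheets, and by $\Aff$. So the $M_\nu$ are pairwise non-isomorphic. A set of two elements has only one cyclic order, so the cyclic orders agree.

Over a small convex subset of $P$ there lies at most one of $b_1,b_2$. There the winding functions agree after a change of lifts, and Lemma~\ref{lem:iso} gives the last claim.
\end{proof}

The construction of the sheets works for every $\varepsilon$. So any closed subset of $[0,1]$ occurs as the set of parameters $t$ at which the fiber is twice pinched.

\section{Final remarks}\label{sec:final}

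Tang~\cite{Ta2} showed that the singular affine structure of the base does not determine a four-dimensional system with multiply pinched fibers. Section~\ref{sec:example} shows that in dimension six a system is not determined even by its base together with its germs along all the fibers of $J$.

We have kept the two standing hypotheses of the semitoric theory, namely that $J$ is proper and that there are no hyperbolic blocks. Proposition~\ref{prop:rigid} is local and does not use properness. Without properness, however, the base need not be contractible, and the cohomology groups in~\eqref{eq:vanish} may contribute further invariants. We do not treat that case here.

\end{document}
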